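\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{assu}[thm]{Assumption}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bT}{\mathbf{T}}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\loc}{loc}
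\DeclareMathOperator{\len}{length}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Dih}{Dih}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title[Dihedral points on curves of genus one]{Dihedral points on curves of genus one and a Hasse principle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine when a genus one curve $C/\Q$ of prime index $p$ has a point over a dihedral field of degree $p$. Under hypotheses which, for a given Jacobian without complex multiplication, hold for a set of primes $p$ of density one, this happens exactly when every prime $v$ with $C(\Q_v)=\emptyset$ is congruent to $\pm1$ modulo $p$. We obtain the Hasse principle for the associated generalised Kummer varieties of dimension $p-1$, with no assumption on Shafarevich--Tate groups. The proof combines the $p$-indivisibility of derived Heegner classes with an anticyclotomic main conjecture for twists by characters of order $p$.
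\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $p\geqslant5$ be a prime and let $C\subset\mathbf{P}^{p-1}$ be a smooth curve of genus one over $\Q$, embedded by a complete linear system $|H|$ of degree $p$. Every genus one curve of index $p$ has such a model, and so does every element of order $p$ in the Shafarevich--Tate group of an elliptic curve \cite{Ca}. Write $E$ for the Jacobian of $C$, $N$ for its conductor, and $a_v$ for its traces of Frobenius. We impose the following conditions from now on.

\begin{assu}\label{assu:E}\hfill
\begin{enumerate}
\item $p\nmid N$ and $a_p\not\equiv0,\pm1\pmod p$.
\item $G_\Q\to\mathrm{Aut}(E[p])$ is onto.
\item $E(\Q_v)[p]=0$ for every prime $v\mid N$.
\end{enumerate}
\end{assu}

For a fixed $E$ without complex multiplication, they hold for a set of primes $p$ of density one \cite{Se72,Se81}.

A general hyperplane meets $C$ in a closed point with Galois group $S_p$. We are interested in sections with a much smaller group. Let $\Dih_p$ be the dihedral group of order $2p$, acting on $\Z/p\Z$, and let $\sgn$ be its quadratic character. A field of degree $p$ over $\Q$ is \emph{dihedral} if its Galois closure has group $\Dih_p$, and its \emph{resolvent} is then the quadratic subfield of that closure. The variety
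\[
Z=\Bigl\{(x_i)\in C^{\Z/p\Z}:\ \sum_i[x_i]\sim H\Bigr\}
\]
is a torsor under $E^{p-1}$ on which $\Dih_p$ acts. For a quadratic field $K$, let $\Dih_p$ act on $\mathrm{Spec}\,K$ through $\sgn$, and put
\[
Y=Z/\Dih_p,\qquad X_K=(Z\times\mathrm{Spec}\,K)/\Dih_p.
\]
The smooth projective models of these varieties have Kodaira dimension zero and are geometrically simply connected. Over $K$, the variety $X_K$ becomes $Z/(\Z/p\Z)$, a generalised Kummer variety of order $p$ in the sense of \cite{Zhu}.

\begin{ques}\label{ques}
Do the smooth projective models of $Y$ and $X_K$ satisfy the Hasse principle? When does $C$ have a point over a dihedral field of degree $p$?
\end{ques}

\subsection{Main results}

Call a prime $v$ \emph{deficient} if $C(\Q_v)=\emptyset$.

\begin{thm}\label{thm:A}
Under Assumption~\ref{assu:E}, the following are equivalent:
\begin{enumerate}
\item $C$ has a point over a dihedral field of degree $p$.
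\item A smooth projective model of $Y$ has points over every completion of $\Q$.
\item Every deficient prime is congruent to $\pm1$ modulo $p$.
\item For infinitely many dihedral fields $F$ of degree $p$, the hyperplanes which meet $C$ in a closed point with residue field $F$ are Zariski dense in $|H|$.
\end{enumerate}
In particular, the smooth projective models of $Y$ satisfy the Hasse principle.
\end{thm}

Condition (3) is empty when $C$ is everywhere locally soluble. Thus every element of order $p$ in the Shafarevich--Tate group of $E/\Q$ is split by infinitely many dihedral fields of degree $p$. The resolvent can also be prescribed, subject to the following condition.

\begin{assu}\label{assu:K}
$K$ is imaginary quadratic, its discriminant is odd and different from $-3$, and every prime dividing $Np$ splits in $K$.
\end{assu}

\begin{thm}\label{thm:B}
Suppose that Assumptions~\ref{assu:E} and \ref{assu:K} hold, and let $\eta$ be the Dirichlet character of $K$. The following are equivalent:
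\begin{enumerate}
\item A smooth projective model of $X_K$ has points over every completion of $\Q$.
\item Every deficient prime $v$ satisfies $v\equiv\eta(v)\pmod p$.
\item Statement (4) of Theorem~\ref{thm:A} holds with fields $F$ of resolvent $K$.
\item $X_K(\Q)$ is Zariski dense in $X_K$.
\end{enumerate}
\end{thm}

\subsection{Outline of the proof}

\c{C}iperiani and Wiles \cite{CW} used Heegner points to find solvable points on everywhere locally soluble genus one curves over $\Q$ with semistable Jacobian. Their theorem does not bound the degree of the point. For Kummer varieties of order $2$, Hasse principles were proved in \cite{SSD,HS,Mo,BM} assuming the finiteness of Shafarevich--Tate groups. Colliot-Th\'el\`ene and Skorobogatov \cite{CTS} have recently removed this assumption for Kummer surfaces attached to products of elliptic curves over $\Q$, using the converse theorems announced by OpenAI (see \cite{OA}). For odd order $p$, Zhu \cite{Zhu} showed that only the $p$-primary Brauer group can obstruct the Hasse principle. We know of no earlier Hasse principle in the literature for $p\geqslant 5$. The twists that arise here are abelian varieties of dimension $p-1$, to which converse theorems for elliptic curves over $\Q$ do not apply.

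Let $c\in\rH^1(\Q,E[p])$ be the class of $(C,H)$. A ring class character $\chi$ of $K$ of order $p$ defines a twist $A$ of $E^{p-1}$ with multiplication by $\Z[\zeta]$, where $\zeta$ is a primitive $p$-th root of unity, and $A[\zeta-1]=E[p]$. Following the descent strategy of \cite{SSD,HS}, with local conditions of the kind studied by Mazur--Rubin \cite{MR07}, we choose $\chi$ in Section~\ref{sec:char} so that the $(\zeta-1)$-Selmer group of $A$ lies in a line containing $c$. It then suffices to show that $A(K)$ is infinite.

Our main external input is the refined Kolyvagin conjecture, proved in the generality we need by Burungale--Castella--Grossi--Skinner \cite{BCGS} after the work of W.~Zhang \cite{Zh}. If no deficient prime splits in $K$, a congruence deduces from it that the Heegner point of $\chi$ has infinite order. Each split deficient prime contributes an Euler factor which vanishes modulo $p$, and the congruence then says nothing. We therefore deform along the anticyclotomic $\Z_p$-extension, where these factors are nonzero modulo $p$, and prove an equality of ideals
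\begin{equation}\label{eq:IMC}
(f)=(\sL^2).
\end{equation}
Here $f$ measures a Selmer group twisted by $\chi$, and $\sL$ is the localization at a prime above $p$ of the twisted Heegner class.

One divisibility in \eqref{eq:IMC} comes from Kolyvagin's method in the form given by Howard \cite{Ho}. We give a full argument in Section~\ref{sec:bound}, because our residual local conditions need not be stable under complex conjugation. The idea of using the indivisibility of derived classes to turn such a divisibility into an equality, through the Selmer group which is strict at one prime above $p$ and relaxed at the other, is due to Burungale--Castella--Kim \cite{BCK}. In Section~\ref{sec:IMC} we combine it with a comparison of Weierstrass degrees in the manner of Greenberg--Vatsal \cite{GV}. Equivariant main conjectures for Heegner points are studied by Castella--Sano \cite{CS2}, whose results we do not use.

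\begin{rem}
We make no claim at the primes excluded by Assumption~\ref{assu:E}. Also, $\Dih_p$ cannot be expected to be replaceable by $\Z/p\Z$. If $C(\Q)=\emptyset$ and $C$ has a point over a cyclic field of degree $p$, then $E$ gains rank over that field. For $p\geqslant7$ this is conjectured to happen for only finitely many such fields \cite{DFK}.
\end{rem}

\section{Local solubility}\label{sec:local}

Let $T=T_pE$. We write $\delta$ for Kummer maps, and $\rH^1_f$ for the local Kummer images in the cohomology of $E[p]$. The pair $(C,H)$ is the twist of $(E,p[O])$ by the class $c$, with $E[p]$ acting by translations, and $v$ is deficient if and only if $\loc_vc\notin\rH^1_f$. The Weil pairing induces a symmetric cup product on $\rH^1(\Q,E[p])$, and $c\cup c$ is twice the period--index obstruction of $c$ \cite{ON}. Since $H$ is a rational divisor, we have
\begin{equation}\label{eq:iso}
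c\cup c=0.
\end{equation}

At $p$ there is an exact sequence $0\to\Fil^+T\to T\to\Fil^-T\to0$, where $\Fil^-T$ is the Tate module of the reduction of $E$. Frobenius acts on $\Fil^-T$ by a unit $\alpha\equiv a_p\pmod p$. Given a complete local $\Z_p$-algebra $R$ and an $R^\times$-valued Galois character $\psi$ which is trivial modulo the maximal ideal, we put $T_\psi=T\otimes R(\psi)$, with the induced filtration. A local class is \emph{ordinary} if its image in the cohomology of $\Fil^-$ is zero.

\begin{lem}\label{lem:Np}\hfill
\begin{enumerate}
\item For $v\mid N$ we have $\rH^i(\Q_v,E[p])=0$ for all $i$, and the Tamagawa number of $E$ at $v$ is prime to $p$.
\item The modules $\rH^1(\Q_p,\Fil^\pm T_\psi)$ are free of rank one over $R$ and commute with base change. The cohomology in other degrees vanishes.
\item Let $R$ be finite. A class in $\rH^1(\Q_p,T_\psi)$ is ordinary if, over some finite abelian extension trivializing $\psi$, it is an $R$-linear combination of Kummer classes.
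\item $\rH^1_f(\Q_p,E[p])$ is the line of ordinary classes.
\end{enumerate}
\end{lem}

\begin{proof}
In (1), the vanishing follows from Assumption~\ref{assu:E}(3), local duality and the Euler characteristic formula. The group $E(\Q_v)$ is the product of $\Z_v$ and a finite group of order prime to $p$, so it has no quotient of order $p$. Part (2) follows from local duality and the Euler characteristic formula too, since the mutually dual modules $\Fil^\pm E[p]$ have no invariants.

Kummer classes have unramified image in the cohomology of $\Fil^-$. So in (3) the image of our class is inflated from $\rH^1(\Q_p^{\rm ab}/\Q_p,\Fil^-T_\psi)$. This group is zero, because a lift of Frobenius is central and acts by a scalar which is not $1$ modulo the maximal ideal. Part (4) follows from (3), as both spaces have dimension one.
\end{proof}

A homomorphism $\rho:G_k\to\Dih_p$ defines an \'etale $k$-algebra $F_\rho$ of degree $p$ and a twist $Z_\rho$ of $Z$. The set $Z_\rho(k)$ consists of the points of $C(F_\rho)$ whose $p$ conjugates sum to a divisor in $|H|$.

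\begin{lem}\label{lem:nec}
Let $v$ be deficient, and let $\rho:G_{\Q_v}\to\Dih_p$ satisfy $C(F_\rho)\neq\emptyset$. Then $\sgn\circ\rho$ is unramified and $v\equiv\sgn\rho(\Fr_v)\pmod p$.
\end{lem}

\begin{proof}
The algebra $F_\rho$ has no factor $\Q_v$, so the image of $\rho$ is $\Z/p\Z$ or $\Dih_p$. Over the field $L$ cut out by $\rho$, the class $c$ becomes a Kummer class.

Suppose that $v=p$. As $\alpha^{2p}\not\equiv1\pmod p$, we have $\rH^0(L,\Fil^-E[p])=0$. Hence $\rH^1(L,\Fil^-E[p])$ has no nonzero unramified class, and $\rH^1(\Q_p,\Fil^-E[p])$ injects into it. So $\loc_pc$ is ordinary, and $p$ is not deficient by Lemma~\ref{lem:Np}(4).

By Lemma~\ref{lem:Np}(1) we now have $v\nmid Np$. Then $\loc_vc$ is ramified and becomes unramified over $L$, so the image of inertia contains $\Z/p\Z$. The image of $\rho$ has no nontrivial normal subgroup of order prime to $p$, so $\rho$ is tame. The image of inertia is therefore cyclic, hence equal to $\Z/p\Z$. Frobenius acts on it both by $v$ and by $\sgn\rho(\Fr_v)$.
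\end{proof}

\begin{lem}\label{lem:split}
Let $v\equiv1\pmod p$ be deficient. Then $\Fr_v$ is unipotent on $E[p]$, and $\loc_vc=\chi_v\cup\theta$ for a ramified character $\chi_v\in\rH^1(\Q_v,\F_p)$ and some $\theta\in E(\Q_v)[p]$. The subspace $\chi_v\cup E(\Q_v)[p]$ of $\rH^1(\Q_v,E[p])$ is its own orthogonal complement.
\end{lem}

\begin{proof}
We have $v\nmid Np$. Let $\sigma$ generate tame inertia and put $\theta=c(\sigma)\neq0$. Since $v\equiv1\pmod p$, the element $\Fr_v$ fixes $\theta$ and has determinant one, so it is unipotent. Choose a character $\chi'$ with $\chi'(\sigma)=1$. The class $u=\loc_vc-\chi'\cup\theta$ is unramified, and both $u$ and $\chi'\cup\theta$ are isotropic. By \eqref{eq:iso} they are orthogonal, which means that the Weil pairing of $\theta$ and $u(\Fr_v)$ is trivial. Thus $u=\chi''\cup\theta$ with $\chi''$ unramified, and we take $\chi_v=\chi'+\chi''$. The subspace in the last assertion is isotropic because $\chi_v\cup\chi_v=0$, and its dimension is $\dim E(\Q_v)[p]=\frac12\dim\rH^1(\Q_v,E[p])$.
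\end{proof}

\section{Residual Selmer groups}\label{sec:Sel}

Until the end of Section~\ref{sec:IMC} we fix $K$ as in Assumption~\ref{assu:K}, and write $p=\fp\overline\fp$ in $K$. Let $\tau$ be a complex conjugation, whose eigenspaces we denote by superscripts $\pm$. Let $K[b]$ be the ring class field of conductor $b$. The field $K$ is ramified at a prime not dividing $Np$, so $G_K\to\mathrm{Aut}(E[p])$ is onto. In particular $E(K^{\rm ab})[p]=0$.

A \emph{Kolyvagin prime of level $\geqslant M$} is a prime $\ell$, inert in $K$, such that $p^M$ divides $\ell+1$ and $a_\ell$. When no level is mentioned, $M=1$. Let $\lambda$ be the prime of $K$ above $\ell$. It splits completely in $K[b]$ if $\ell\nmid b$, and $G_{K_\lambda}$ acts trivially on $E[p^M]$. The completion of $K[\ell]$ above $\lambda$ is totally ramified of degree $\ell+1$ over $K_\lambda$. A local class is \emph{transverse} if it vanishes over this completion.

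The two eigenspaces of $\rH^1(K_\lambda,E[p])$ are orthogonal to each other. Each is a hyperbolic plane, whose two isotropic lines are its unramified and its transverse part (see \cite[\S8]{Gr} and \cite[\S1]{Ho}). The space $\rH^1(\Q_p,E[p])$ is also a hyperbolic plane. At $\fp$ and $\overline\fp$ we use the word transverse for its isotropic line other than $\rH^1_f$.

Let $\cF$ be the Selmer structure on $E[p]$ over $K$ given by the spaces $\rH^1_f$. Let $\cG$ be any $\tau$-stable self-dual Selmer structure which differs from $\cF$ only above finitely many split primes not dividing $Np$. If $n$ is a product of distinct Kolyvagin primes, and possibly of $p$, we write $\Sel_\cG(n)\subset\rH^1(K,E[p])$ for the Selmer group with the transverse condition above $n$ and the condition $\cG$ elsewhere.

\begin{lem}\label{lem:flip}
Let $q\nmid n$ be a Kolyvagin prime or $p$, and let $\epsilon$ be a sign. Exactly one of $\Sel_\cG(n)^\epsilon$ and $\Sel_\cG(nq)^\epsilon$ has nonzero localization at $q$, and it contains the other with codimension one. Moreover,
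\[
\dim\Sel_\cG(n)\equiv\dim\Sel_\cF(1)\pmod2.
\]
\end{lem}

\begin{proof}
Relax the condition at $q$. By global duality, the image of the $\epsilon$-part of the resulting group in the hyperbolic plane at $q$ is its own orthogonal complement. It is thus one of the two isotropic lines, which proves the first claim. It follows that the parity of $\dim\Sel_\cG(n)$ is independent of $n$. By \cite[Thm.~1.4]{MR07}, the difference $\dim\Sel_\cG(1)-\dim\Sel_\cF(1)$ has the parity of $\sum_w\dim\cF_w/(\cF_w\cap\cG_w)$. The terms of this sum come in equal pairs $w,\overline w$.
\end{proof}

\begin{lem}\label{lem:cheb}
Let $U\subset\rH^1(K,E[p])$ be a finite $\tau$-stable subspace, and let $V$ be a finite subspace of $(K^\times/K^{\times p})^-=\rH^1(K,\mu_p)^-$. Let $M\geqslant1$, and let $\varphi^\pm:U^\pm\to E[p]^\pm$ and $\varphi:V\to\mu_p$ be linear maps. There are infinitely many Kolyvagin primes $\ell$ of level $\geqslant M$ at which $U$ and $V$ are unramified and, for a suitable choice of $\Fr_\lambda$,
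\[
u(\Fr_\lambda)=\varphi^+(u^+)+\varphi^-(u^-)\quad(u\in U),\qquad a(\Fr_\lambda)=\varphi(a)\quad(a\in V).
\]
\end{lem}

\begin{proof}
Put $K'=K(E[p^M])$. The group $\Gal(K'/K)$ contains the Teichm\"uller lift of the scalar $2$, which is central and acts nontrivially on both $E[p]$ and $\mu_p$. So $U$ and $V$ restrict injectively to $K'$. Since $E[p]$ and $\mu_p$ are absolutely irreducible and not isomorphic, evaluation gives a surjection
\[
G_{K'}\longrightarrow\Hom(U,E[p])\times\Hom(V,\mu_p).
\]
For $g\in G_{K'}$ we have $u((\tau g)^2)=(1\pm\tau)u(g)$ if $u\in U^\pm$, and $a((\tau g)^2)=a(g)^2$ if $a\in V$. Choose $g$ giving the required values, and apply the Chebotarev theorem to $\tau g$.
\end{proof}

A vector space over $\F_p$ is not a union of three hyperplanes. So we can make $\loc_\ell$ vanish on a given $\tau$-stable subspace of $U$, while keeping it nonzero on up to three classes of each sign outside that subspace.

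\section{Derived Heegner classes}\label{sec:Heeg}

Fix a parametrization $X_0(N)\to E$ sending $\infty$ to $O$, composed of the optimal one and an isogeny of degree prime to $p$. Let $P[b]\in E(K[b])$ be the usual Heegner points, for $b$ prime to $N$ and to the discriminant of $K$. For a prime $q\nmid b$ they satisfy
\begin{equation}\label{eq:norm}
\mathrm{Tr}_{K[bq]/K[b]}P[bq]=
\begin{cases}
a_qP[b]&\text{if $q$ is inert,}\\
(a_q-\Fr_w-\Fr_{\overline w})P[b]&\text{if $q=w\overline w$ splits.}
\end{cases}
\end{equation}
In the inert case, $P[bq]\equiv\Fr_qP[b]$ at every place above $q$. For $p\nmid b$ and $k\geqslant1$, the elements
\[
Q[bp^k]=\alpha^{-k}\bigl(P[bp^k]-\alpha^{-1}P[bp^{k-1}]\bigr)\in E(K[bp^k])\otimes\Z_p
\]
are trace compatible in $k$, and their trace to $K[b]$ is $(1-\alpha^{-1}\Fr_\fp)(1-\alpha^{-1}\Fr_{\overline\fp})P[b]$. See \cite[\S3]{PR} and \cite[\S3]{Gr} for these relations.

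For a Kolyvagin prime $\ell$, fix a generator $\sigma_\ell$ of $G_\ell=\Gal(K[\ell]/K[1])$ and put $D_\ell=\sum_{i=0}^\ell i\sigma_\ell^i$. Put $G_n=\prod_{\ell\mid n}G_\ell$ and $D_n=\prod_{\ell\mid n}D_\ell$. Let $m$ be prime to $Np$ and to the discriminant of $K$, let $R$ be a finite local $\Z/p^M\Z$-algebra, and let $\psi:\Gal(K[mp^\infty]/K)\to R^\times$ be residually trivial. Let $n$ be a product of distinct Kolyvagin primes of level $\geqslant M$ not dividing $m$. For large $k$, consider
\begin{equation}\label{eq:kappa}
\sum_{g\in\Gal(K[mnp^k]/K)/G_n}\delta\bigl(gD_nQ[mnp^k]\bigr)\otimes\psi(g)\ \in\ \rH^1(K[mnp^k],T_\psi).
\end{equation}
This class is Galois invariant, by \eqref{eq:norm} and the identity $(\sigma_\ell-1)D_\ell=\ell+1-\sum_i\sigma_\ell^i$. As $E(K^{\rm ab})[p]=0$, it descends uniquely to a class $\kappa_n(m,\psi)\in\rH^1(K,T_\psi)$. The result is independent of $k$ and functorial in $R$. For profinite $R$ we pass to the limit, provided that $n=1$ or $p^MR=0$.

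\begin{prop}\label{prop:KS}
The class $\kappa_n(m,\psi)$ is unramified outside $mnNp$, ordinary above $p$, and transverse above $n$. If $\ell\nmid mn$ is a Kolyvagin prime of level $\geqslant M$, then $\loc_\ell\kappa_n(m,\psi)$ and $\loc_\ell\kappa_{n\ell}(m,\psi)$ have the same annihilator in $R$.
\end{prop}

\begin{proof}
The first property is clear from \eqref{eq:kappa}, and the second follows from Lemma~\ref{lem:Np}(3). For $\ell\mid n$, the operator $D_\ell$ acts on reductions of points above $\ell$ as multiplication by $\ell(\ell+1)/2$. So \eqref{eq:kappa} is locally trivial above $\ell$, which is the third property.

The last property is Kolyvagin's computation (\cite[Prop.~6.2]{Gr}, \cite[Prop.~1.7.4]{Ho}), which uses only \eqref{eq:norm} and the congruence following it. Since $\lambda$ splits completely in $K[mnp^k]$, it applies to each term of \eqref{eq:kappa} separately. Let $\widetilde Q$ be the reduction of $gD_nQ[mnp^k]$ at a fixed place above $\ell$. The term of index $g$ for $n$, evaluated at $\Fr_\lambda$, and the term of index $g$ for $n\ell$, evaluated at $\sigma_\ell$, reduce respectively to
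\[
\frac{a_\ell\Fr_\ell-(\ell+1)}{p^M}\,\widetilde Q\qquad\text{and}\qquad\pm\frac{a_\ell-(\ell+1)\Fr_\ell}{p^M}\,\widetilde Q,
\]
with a sign independent of $g$. As $\Fr_\ell^2$ fixes $\widetilde Q$, these differ by the automorphism $\pm\Fr_\ell$ of $E[p^M]$. Summing over $g$, we find that the values which determine the two localizations differ by an $R$-linear automorphism of $T_\psi$.
\end{proof}

Taking $m=1$, $R=\F_p$ and $\psi=1$ gives classes $\kappa_n\in\Sel_\cF(n)$. Up to the unit $(1-\alpha^{-1})^2$, they are Kolyvagin's classes modulo $p$.

\begin{thm}[Burungale--Castella--Grossi--Skinner]\label{thm:BCGS}
Let $p>3$ be a good ordinary prime for $E$ such that $G_\Q\to\mathrm{Aut}(E[p])$ is onto and $p$ divides no Tamagawa number of $E$. Let $K$ satisfy Assumption~\ref{assu:K}. Then $\kappa_n\neq0$ for some $n$.
\end{thm}

\begin{proof}
By \cite[Thm.~B]{BCGS}, the divisibility index of Kolyvagin's system is the $p$-adic valuation of the product of the Tamagawa numbers, which here is zero. The main conjecture required there is proved in \cite{BCS}. See also \cite[\S1.1]{CS1}.
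\end{proof}

The theorem applies to us by Lemma~\ref{lem:Np}(1). We need to know exactly which classes are nonzero, and for this we adapt the connectivity argument of \cite[\S4.3]{MR04}.

\begin{cor}\label{cor:core}
Let $n$ be a product of distinct Kolyvagin primes. Then $\kappa_n\neq0$ if and only if $\dim\Sel_\cF(n)=1$. Every group $\Sel_\cG(n)$ or $\Sel_\cG(pn)$ has odd dimension.
\end{cor}

\begin{proof}
Call $n$ \emph{core} if $\dim\Sel_\cF(n)=1$. Suppose that $\kappa_n\neq0$. Choose $\ell\nmid n$ such that $\loc_\ell$ is nonzero on $\kappa_n$ and on each nonzero eigenspace of $\Sel_\cF(n)$. Then $\loc_\ell\kappa_{n\ell}\neq0$. If both eigenspaces were nonzero, Lemma~\ref{lem:flip} would give $\loc_\ell\Sel_\cF(n\ell)=0$. So one of them vanishes. If the other had dimension at least two, both eigenspaces of $\Sel_\cF(n\ell)$ would be nonzero, contradicting the same argument for $n\ell$. Hence $n$ is core. The parity assertion now follows from Theorem~\ref{thm:BCGS} and Lemma~\ref{lem:flip}.

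If $n$ and $n\ell$ are both core, then $\loc_\ell$ is injective on both Selmer groups by Lemma~\ref{lem:flip}. So $\kappa_n\neq0$ if and only if $\kappa_{n\ell}\neq0$. It remains to join any two core integers $n\neq n'$ by such steps, which we do by induction on the number of primes dividing exactly one of them. Let $n^*$ be obtained from $n$ by adding or removing one such prime. The eigenspaces of $\Sel_\cF(n^*)$ have dimensions $\{0,1\}$ or $\{2,1\}$. Choose $q\nmid nn'$ such that $\loc_q$ is nonzero on every nonzero eigenspace for $n$, $n^*$ and $n'$. Then $nq$, $n^*q$ and $n'q$ are core. So $n$ is joined to $n^*q$ through $nq$, and $n'$ is joined to $n'q$. The induction hypothesis applies to $n^*q$ and $n'q$.
\end{proof}

\section{Choice of the character}\label{sec:char}

Until the end of Section~\ref{sec:IMC}, assume that every deficient prime $v$ satisfies $v\equiv\eta(v)\pmod p$. Let $s$ be the product of the split deficient primes, and $n_0$ the product of the inert ones. Let $\cG$ be the structure given by $\chi_v\cup E(\Q_v)[p]$ at both places above each $v\mid s$, with $\chi_v$ as in Lemma~\ref{lem:split}, and by $\cF$ elsewhere.

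If $v\mid n_0$, then $\rH^1(\Q_v,E[p])\neq0$, so $a_v\equiv v+1\equiv0\pmod p$ and $v$ is a Kolyvagin prime. The localization of $c$ at $v$ is a ramified eigenclass, isotropic by \eqref{eq:iso}, and hence transverse. Thus $c\in\Sel_\cG(n_0)^+$.

\begin{prop}\label{prop:char}
There are infinitely many pairs $(n,\chi)$, where $n$ is a product of distinct Kolyvagin primes and $\chi:G_K\to\F_p$ is a nonzero ring class character of conductor $m=sn$, such that:
\begin{enumerate}
\item $\chi$ restricts to $\pm\chi_v$ at the places above each $v\mid s$;
\item $\Sel_\cG(n)$ has dimension one and contains $c$;
\item $\kappa_n$ spans the one-dimensional space $\Sel_\cF(n)$, and $\loc_\fp\kappa_n\neq0$ if $s>1$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $J$ be the group of id\`eles of $K$ which are units at all finite places not dividing $s$. Let $\cV\subset K^\times/K^{\times p}$ be the finite group of classes whose valuations at those places are divisible by $p$. The image of $\cV$ in $J/J^p$ is the kernel of the map to the id\`ele class group modulo $p$-th powers. So a character $J\to\F_p$ extends to an $\F_p$-valued id\`ele class character if and only if it kills $\cV$.

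We build such a character as a sum of local ones. Take $\chi_v$ and $-\chi_v$ at the two places above $v\mid s$, and a nonzero character of the local units at each prime dividing $n$. The sum is anti-invariant under $\tau$, so it kills $\cV^+$. Begin with $n=n_0$ and arbitrary choices at its prime factors. By Lemma~\ref{lem:cheb} we can adjoin to $n$ an arbitrarily large prime $\ell$, with $\loc_\ell c=0$, whose $p$-th power residue symbol cancels the resulting functional on $\cV^-$. Every further prime $\ell$ adjoined to $n$ will have $\loc_\ell c=0$ and trivial residue symbol on $\cV^-$. At every stage, therefore, $c\in\Sel_\cG(n)$ and our character extends. The anti-invariant part $\chi$ of an extension is trivial on the id\`eles of $\Q$. It is a ring class character of conductor $sn$ satisfying (1).

Suppose that $s>1$. Consider the six spaces $\Sel_\cG(n)^\pm$, $\Sel_\cF(n)^\pm$ and $\Sel_\cF(pn)^\pm$. Since $c$ is ramified above $s$, only $\Sel_\cG(n)^+$ contains it. Adjoin primes one at a time, each chosen so that $\loc_\ell$ is nonzero on all those of the six spaces which are not contained in $\F_pc$. By Lemma~\ref{lem:flip}, these spaces lose one dimension and the others gain one. After finitely many steps $\dim\Sel_\cG(n)^+$ stays in $\{1,2\}$, and the other five dimensions stay in $\{0,1\}$. By the parity in Corollary~\ref{cor:core}, the groups $\Sel_\cF(n)$ and $\Sel_\cF(pn)$ then have dimension one, and the dimensions of $\Sel_\cG(n)^\pm$ alternate between $(1,0)$ and $(2,1)$. We stop at $(1,0)$, which gives (2). Part (3) follows from Corollary~\ref{cor:core} and from Lemma~\ref{lem:flip} with $q=p$.

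If $s=1$, then $\cG=\cF$. The same procedure, applied only to $\Sel_\cF(n)^\pm$, reaches total dimension one whether or not $c$ is zero.
\end{proof}

\section{Bounds for twisted Selmer groups}\label{sec:bound}

Fix $(n,\chi)$ as in Proposition~\ref{prop:char}, with $m=sn$. Put $\cO=\Z_p[\zeta]$ and $\pi=\zeta-1$. Let $K_\infty/K$ be the anticyclotomic $\Z_p$-extension, with Galois group $\Gamma$, and write $\Lambda=\cO[[\Gamma]]=\cO[[t]]$ with $1+t$ a generator of $\Gamma$. Define
\[
\Psi(g)=\zeta^{\chi(g)}\cdot g|_{K_\infty}\in\Lambda^\times,\qquad\bT=T_\Psi,\qquad\bz=\kappa_1(m,\Psi)\in\rH^1(K_\Sigma/K,\bT),
\]
where $K_\Sigma$ is the maximal extension of $K$ unramified outside $mNp$. Let $\sL\in\Lambda$ be the coordinate of $\loc_\fp\bz$ in a basis of $\rH^1(K_\fp,\Fil^+\bT)$.

A \emph{point} $x$ is a continuous $\cO$-algebra map from $\Lambda$ to the ring of integers $R$ of a finite extension of $\Q_p(\zeta)$. We write $\varpi$, $\F$ and $\ord$ for a uniformizer, the residue field and the normalized valuation of $R$. Put $\psi=x\circ\Psi$ and $W=W_\psi=T_\psi\otimes\Q_p/\Z_p$, and identify $W[\varpi^k]$ with $T_\psi/\varpi^k$. Lengths are taken over $R$.

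At a place $w\mid m$, inertia acts on $T_\psi$ by a nontrivial character with values in $\mu_p$. By inflation--restriction, the cohomology over $K_w$ of $T_\psi$, $W$ and $W[\varpi^k]$ is killed by $\pi^2$, and hence by $p$.

Let $d$ be a product of distinct Kolyvagin primes of level $\geqslant k$ not dividing $m$. Let $H_k(d)\subset\rH^1(K,W[\varpi^k])$ consist of the classes which are unramified outside $dmNp$, ordinary above $p$, transverse above $d$, and zero in $\rH^1(K_w,W)$ for all $w\mid m$. The last condition amounts to lying in the image of $\rH^1(K_w,T_\psi)$. These groups have two formal properties.
\begin{enumerate}
\item[(a)] If $k\leqslant k'$ and both groups are defined, then $H_k(d)=H_{k'}(d)[\varpi^k]$, and the reduction map $H_{k'}(d)\to H_k(d)$ is multiplication by $\varpi^{k'-k}$. Indeed $E(K)[p]=0$, and each local condition at level $k$ is the inverse image of the one at level $k'$.
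\item[(b)] The local conditions for $\psi$ and $\psi^{-1}$ are exact annihilators under local duality, and conjugation by $\tau$ exchanges the two Selmer structures $R$-linearly.
\end{enumerate}

If $\bz(x)\neq0$, write $\bz(x)=\varpi^{i(x)}y$ with $y$ indivisible in the torsion-free module $\rH^1(K_\Sigma/K,T_\psi)$. By Lemma~\ref{lem:Np}(2), the class $y$ is ordinary. Its reduction generates a free $R/\varpi^k$-submodule of $H_k(1)$.

\begin{prop}\label{prop:bound}
If $\bz(x)\neq0$ and $k>i(x)+\ord p$, then
\[
\len H_k(1)\leqslant k+2i(x)+2\ord p.
\]
\end{prop}

\begin{proof}
We use only primes of level $\geqslant2k$. Put $\xi_d=p\,\kappa_d(m,\psi\bmod\varpi^k)$ and $o(d)=\len R\xi_d$. The factor $p$ kills the localizations above $m$, so $\xi_d\in H_k(d)$ by Proposition~\ref{prop:KS}. For the same reason $\xi_d$ lifts to $H_{2k}(d)$. Decomposing $H_{2k}(d)$ into cyclic modules and using (a), we see that $\xi_d$ lies in a free $R/\varpi^k$-submodule of $H_k(d)$. Hence
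\begin{equation}\label{eq:div}
\xi_d\in\varpi^{k-o(d)}H_k(d).
\end{equation}

For $\ell\nmid dm$, relax the condition at $\ell$ in $H_k(d)$, and let $B$ be the image of the resulting group in $\rH^1(K_\lambda,W[\varpi^k])$. The latter module has length $4k$. By global duality and (b), the annihilator of $B$ is $\tau B$, so $\len B=2k$. The submodules $B_f=\loc_\ell H_k(d)$ and $B_{\rm tr}=\loc_\ell H_k(d\ell)$ of $B$ meet trivially, and the two localization maps have the same kernel. Therefore
\begin{equation}\label{eq:step}
\len H_k(d)-\len H_k(d\ell)=\len B_f-\len B_{\rm tr}\leqslant2k-2\len B_{\rm tr}.
\end{equation}

Suppose that $\xi_d\neq0$. Call $\ell$ \emph{good} for $d$ if $\loc_\ell$ is nonzero on the socle of $R\xi_d$, which is a line in $H_1(d)$. In that case $\loc_\ell\xi_{d\ell}$ generates a module of length $o(d)>0$, by Proposition~\ref{prop:KS}. In particular $\xi_{d\ell}\neq0$, and \eqref{eq:div} for $d\ell$ gives $\len B_{\rm tr}\geqslant k-o(d\ell)+o(d)$. By \eqref{eq:step}, the quantity
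\[
\len H_k(d)+2o(d)
\]
does not decrease when a good prime is adjoined. It is at most $3k$ if $\dim_\F H_1(d)\leqslant1$. Since $o(1)=k-i(x)-\ord p>0$, it suffices to reach such a $d$ from $1$ by adjoining good primes.

So suppose that $H_1(d)\subset\rH^1(K,E[p])\otimes\F$ has dimension at least two. We show that one or two good primes lower its dimension. In what follows $B$, $B_f$ and $B_{\rm tr}$ are taken at level $1$, so that $\dim B=2$.

Assume first that $H_1(d)$ lies in neither eigenspace of $\tau$. Choose $u_1\in H_1(d)$ with $u_1^+$ and $u_1^-$ both nonzero, and $u_2\in H_1(d)$ independent of $u_1$. Then $u_1^+\otimes u_2^-\neq u_2^+\otimes u_1^-$. Identifying $E[p]^\pm$ with $\F_p$, the determinant
\[
\varphi^+(u_1^+)\varphi^-(u_2^-)-\varphi^+(u_2^+)\varphi^-(u_1^-)
\]
is thus a nonzero bilinear form in the data $(\varphi^+,\varphi^-)$ of Lemma~\ref{lem:cheb}. Goodness is ensured by the nonvanishing of one nonzero linear form in the same data. The product of the two forms has degree $3<p$, so it does not vanish at every $\F_p$-point. We obtain a good $\ell$ with $\dim B_f=2$. Then $B_{\rm tr}=0$, and the dimension drops by two.

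Assume next that $H_1(d)$ lies in the $\epsilon$-eigenspace, and take any good $\ell$. Then $B_f$ is the unramified line of sign $\epsilon$. If $B_{\rm tr}=0$, the dimension drops. Otherwise $B_{\rm tr}$ is a line orthogonal to $\tau B_f=B_f$, so it has sign $-\epsilon$, and the dimension is unchanged. But $H_1(d\ell)$ also contains the kernel of $\loc_\ell$ on $H_1(d)$, which is nonzero of sign $\epsilon$. So the first case applies to $d\ell$.
\end{proof}

Now define
\[
S^m(x)=\ker\bigl(\rH^1(K_\Sigma/K,W)\to\rH^1(K_\fp,W)\bigr),
\]
and let $S(x)\subset S^m(x)$ be the subgroup of classes which vanish at all $w\mid m$. No condition is imposed at $\overline\fp$.

\begin{cor}\label{cor:bound}
Suppose that $\sL(x)\neq0$. Then $\len S(x)\leqslant2\ord\sL(x)+2\ord p$. If moreover $\dim H_1(1)=1$, then $\len S(x)\leqslant2\ord\sL(x)-2i(x)$.
\end{cor}

\begin{proof}
The coordinate of $\loc_\fp y$ has valuation $j=\ord\sL(x)-i(x)$. Take $k$ large. The classes of $S(x)[\varpi^k]$ which are ordinary at $\overline\fp$ form the kernel of $\loc_\fp$ on $H_k(1)$, and this kernel has length at most $\len H_k(1)-(k-j)$. The quotient of $S(x)[\varpi^k]$ by it embeds in $\rH^1(K_{\overline\fp},\Fil^-W[\varpi^k])\simeq R/\varpi^k$. By global reciprocity its image annihilates $\loc_{\overline\fp}(\tau y)$, so it has length at most $j$. Thus
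\[
\len S(x)[\varpi^k]\leqslant\len H_k(1)-k+2j.
\]
The first claim follows from Proposition~\ref{prop:bound}. For the second, note that $H_k(1)$ is then cyclic.
\end{proof}

\section{A twisted main conjecture}\label{sec:IMC}

We first construct the algebraic side of \eqref{eq:IMC}.

\begin{lem}\label{lem:f}
There is $f\in\Lambda$ such that, for every point $x$ at which $S(x)$ is finite,
\[
\ord f(x)=\len S(x)+\sum_{w\mid m}\len\rH^0(K_w,W).
\]
Each term of the sum is at most $2\ord\pi$.
\end{lem}

\begin{proof}
The mapping fibre of $\mathbf{R}\Gamma(K_\Sigma/K,\bT)\to\mathbf{R}\Gamma(K_\fp,\bT)$ is a perfect complex whose formation commutes with base change \cite[\S1.6]{FK}. Both terms have Euler characteristic $-2$. Since $\rH^0(K,E[p])=\rH^2(K_\fp,E[p])=0$, the fibre has residual cohomology only in degrees $1$ and $2$. It is therefore represented by a square matrix over $\Lambda$, whose determinant we call $f$. As $\rH^0(K_\fp,W)=0$, the kernel of this matrix on a power of $R\otimes\Q_p/\Z_p$ is $S^m(x)$. So $\ord f(x)=\len S^m(x)$.

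By global duality, the cokernel of $S^m(x)\to\bigoplus_{w\mid m}\rH^1(K_w,W)$ is dual to a quotient of the group of classes in $\rH^1(K_\Sigma/K,T_{\psi^{-1}})$ which vanish at $\overline\fp$. Conjugation by $\tau$ identifies that group with the Tate module of $S(x)$, which is zero. Finally, $\rH^1(K_w,W)$ is dual to
\[
\rH^1(K_w,T_{\psi^{-1}})\simeq\rH^0(K_w,W_{\psi^{-1}})\simeq\rH^0(K_{\overline w},W)\subset W[\pi].\qedhere
\]
\end{proof}

Let $r$ be the number of prime factors of $n$. For $v\mid s$, let $\gamma_v\in\Gamma$ be the Frobenius of a place $w\mid v$. It is nontrivial, because if $\beta$ generates a power of $w$ then $\beta/\overline\beta$ is not a root of unity. Since $a_v\equiv2\pmod p$, in $\Lambda/\pi=\F_p[[t]]$ we have
\[
\mathcal{E}:=\prod_{v\mid s}(a_v-\gamma_v-\gamma_v^{-1})=\prod_{v\mid s}\bigl(-\gamma_v^{-1}(\gamma_v-1)^2\bigr)\neq0.
\]
Let $e$ be the $t$-adic valuation of $\mathcal{E}$. Write $\overline\Psi=\Psi\bmod\pi$, which is a character of $\Gamma$.

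\begin{lem}\label{lem:cong}
We have $\bz=\pi^r\bz'$, where $\bz'\equiv u\,\mathcal{E}\,\kappa_n(1,\overline\Psi)\pmod\pi$ for some $u\in\F_p^\times$.
\end{lem}

\begin{proof}
Put $\Gamma_k=\Gal(K_\infty\cap K[p^k]/K)$. The image of $\bz$ at level $\Gamma_k$ is the invariant element $\sum_g\delta(gQ[mp^k])\otimes\Psi(g)$ of the torsion-free module $\rH^1(K[mp^k],T)\otimes\cO[\Gamma_k]$. It suffices to argue in this module, since restriction to $K[mp^k]$ is an isomorphism onto the invariants, both integrally and modulo $\pi$.

We first sum over $\Gal(K[mp^k]/K[p^k])=\prod_{q\mid m}\Gal(K[q]/K[1])$. This applies to $Q[mp^k]$ the product of the operators $\Theta_q=\sum_g\zeta^{\chi(g)}g$, with $g$ running over the factor of index $q$. Let $\mathrm{Tr}_q$ be the trace of that factor. For $v\mid s$ we have $\Theta_v\equiv\mathrm{Tr}_v\pmod\pi$. For $\ell\mid n$ we have
\[
\Theta_\ell=\mathrm{Tr}_\ell+\pi D_\ell',\qquad D_\ell'\equiv\chi(\sigma_\ell)D_\ell\pmod\pi,\qquad\chi(\sigma_\ell)\neq0.
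\]
By \eqref{eq:norm}, each occurrence of $\mathrm{Tr}_\ell$ contributes a factor $a_\ell$, which is divisible by $\pi^2$. So the result is $\pi^r$ times an element congruent modulo $\pi$ to
\[
\prod_{\ell\mid n}\chi(\sigma_\ell)\cdot\prod_{v=w\overline w\,\mid\,s}(a_v-\Fr_w-\Fr_{\overline w})\,D_nQ[np^k].
\]
Summing over the remaining cosets and comparing with \eqref{eq:kappa} gives the lemma.
\end{proof}

We use two sequences of points. For $h\geqslant1$, let $x_h$ have $R=\cO[\pi^{1/h}]$ and $t\mapsto\varpi=\pi^{1/h}$. For $a\geqslant1$, let $x'_a$ have $R=\cO$ and $t\mapsto p^a$. The first sequence tends to the boundary of the disc, and the second to its centre.

\begin{lem}\label{lem:res}\hfill
\begin{enumerate}
\item At $x_h$ with $h>e$, we have $\sum_{w\mid m}\len\rH^0(K_w,W)=2rh+2e$ and $H_1(1)\subset\Sel_\cF(n)$.
\item At $x'_a$, and at the point $t\mapsto0$ with $R=\cO$, we have $H_1(1)\subset\Sel_\cG(n)$.
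\end{enumerate}
\end{lem}

\begin{proof}
By Lemma~\ref{lem:Np}, only the conditions at $w\mid m$ need to be compared. There the condition defining $H_1(1)$ consists of the cocycles $g\mapsto(g-1)\omega$, where $\omega\in W$ and $\varpi\omega\in\rH^0(K_w,W)\subset W[\pi]$. Note that $\omega\in W[p]$.

Let $w=\lambda$ divide $n$. The absolute Galois group of the completion of $K[\ell]$ acts trivially on $W[p]$, so these cocycles are transverse at every point. Also $\rH^0(K_\lambda,W)=W[\pi]$, which has length $2h$ at $x_h$.

Let $w\mid v\mid s$, and consider $x_h$. On $W[\pi]=E[p]\otimes\F_p[t]/t^h$, Frobenius acts by $\Fr_v\otimes\gamma_v^{\pm1}$. As $\Fr_v$ is unipotent, the length of $\rH^0(K_w,W)$ is the $t$-adic valuation of $(\gamma_v-1)^2$. These lengths add up to $2e$ over all $w\mid s$. Each is at most $e<h$, so $\omega\in W[\pi]$ and the cocycles are unramified. This proves (1).

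At the points in (2), an element $g\in G_{K_w}$ acts on $W[\pi^2]=E[p]\otimes\cO/\pi^2$ by $g\otimes(1+\chi(g)\pi)$. So the classes of the cocycles are $\chi\cup\theta$ with $\theta\in E(K_w)[p]$. By Proposition~\ref{prop:char}(1), this is the condition $\cG$.
\end{proof}

\begin{thm}\label{thm:IMC}
If $s>1$, then $\sL\neq0$ and $(f)=(\sL^2)$ as ideals of $\Lambda$.
\end{thm}

\begin{proof}
The class $\kappa_n(1,\overline\Psi)$ reduces modulo $t$ to $\kappa_n$, and $\loc_\fp\kappa_n\neq0$. By Lemma~\ref{lem:cong} and Weierstrass preparation, $\sL$ is therefore a unit times $\pi^rP_\sL$, with $P_\sL$ a distinguished polynomial of degree $e$.

By Corollary~\ref{cor:bound} and Lemma~\ref{lem:f}, there is a constant $\nu$ independent of $x$ such that
\[
\ord f(x)\leqslant2\ord\sL(x)+\nu\ord p
\]
whenever $\sL(x)\neq0$. So $f\neq0$, and $\sL^2/f$ is bounded on the open unit disc away from a finite set. It thus has no poles, and the distinguished polynomial $P_f$ of $f$ divides $P_\sL^2$.

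Now take $x=x_h$ with $h$ large. By Lemma~\ref{lem:res}(1), the space $H_1(1)$ is spanned by $\kappa_n$. Hence $\loc_\fp y$ is nonzero modulo $\varpi$, that is, $\ord\sL(x_h)=i(x_h)$. Corollary~\ref{cor:bound} gives $S(x_h)=0$, and then Lemmas~\ref{lem:f} and \ref{lem:res}(1) give $\ord f(x_h)=2rh+2e$. On the other hand, if $f$ is a unit times $\pi^\mu P_f$, then $\ord f(x_h)=\mu h+\deg P_f$ for large $h$. So $\mu=2r$ and $\deg P_f=2e$, whence $P_f=P_\sL^2$.
\end{proof}

\begin{cor}\label{cor:rank}
Let $L/K$ be the extension cut out by $\chi$. Then $\mathrm{rank}\,E(L)>\mathrm{rank}\,E(K)$.
\end{cor}

\begin{proof}
By construction, the specialization $\bz(0)$ at $t=0$ is the Kummer class of an element of $E(L)\otimes\cO$ on which $\Gal(L/K)$ acts by a nontrivial character. So it suffices to show that $\bz(0)\neq0$.

If $s=1$, then $\mathcal{E}=1$, and Lemma~\ref{lem:cong} shows that $\bz'(0)$ reduces to $u\kappa_n\neq0$. As the cohomology is torsion-free, $\bz(0)=\pi^r\bz'(0)\neq0$.

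Let $s>1$, and take $x=x'_a$ with $a$ large, so that $\sL(x)\neq0$. By Lemma~\ref{lem:res}(2) and Proposition~\ref{prop:char}(2), we have $\dim H_1(1)=1$. Theorem~\ref{thm:IMC}, Lemma~\ref{lem:f} and Corollary~\ref{cor:bound} give
\[
2\ord\sL(x)=\ord f(x)\leqslant2\ord\sL(x)-2i(x)+2\,\#\{w:w\mid m\}.
\]
So $i(x'_a)$ is bounded as $a$ grows. If $\bz(0)$ were zero, then $\bz(x'_a)$ would vanish modulo $p^a$, and hence be divisible by $p^a$. This is impossible for large $a$.
\end{proof}

\section{Proofs of the main theorems}

A smooth variety with a $\Q_v$-point has a Zariski dense set of them. So if a smooth projective model of $Y$ or $X_K$ has a $\Q_v$-point, it has one in the open set over which $\Dih_p$ acts freely. The fibre over such a point gives $\rho:G_{\Q_v}\to\Dih_p$ with $Z_\rho(\Q_v)\neq\emptyset$. In the case of $X_K$, the character $\sgn\circ\rho$ is that of $K$.

\begin{proof}[Proof of Theorem~\ref{thm:B}]
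The preceding remark and Lemma~\ref{lem:nec} show that (1) implies (2). If $\rho:G_\Q\to\Dih_p$ has resolvent $K$, there are finite surjective morphisms from $Z_\rho$ to $X_K$ and to $|H|$. So (3) implies (4). Clearly (4) implies (1).

Assume (2). Take $(n,\chi)$ as in Proposition~\ref{prop:char}, and let $L$ be the field cut out by $\chi$. Then $\Gal(L/\Q)\simeq\Dih_p$. Let $\rho$ be the resulting homomorphism, so that $F=F_\rho$ is the dihedral field $L^\tau$. Put
\[
A=\ker\bigl(\mathrm{Tr}:\mathrm{Res}_{F/\Q}E\to E\bigr).
\]
The variety $Z_\rho$ is a torsor under $A$. Its class is the image of $c$ under the diagonal embedding $E[p]\to A$.

Over $K$, the variety $A$ is the kernel of the trace on $\mathrm{Res}_{L/K}E$. The group $\Gal(L/K)$ gives it an action of $\Z[\zeta]$, which we normalize so that $A[p^\infty]$ is the module $W$ at the point $t=0$. The subgroup $A[\pi]$ is the diagonal $E[p]$. By Corollary~\ref{cor:rank}, the submodule
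\[
A(K)\otimes\Q_p/\Z_p\subset\rH^1(K,W)
\]
is nonzero. Its classes are locally trivial away from $p$. Above $p$, where $A$ has good reduction, their images in the cohomology of $\Fil^-W$ are unramified, and hence zero. So the $\pi$-torsion of this submodule is a nonzero subspace of $H_1(1)$. By Lemma~\ref{lem:res}(2) and Proposition~\ref{prop:char}(2), it equals $\Sel_\cG(n)$ and contains $c$. Thus $c$ maps to zero in $\rH^1(K,A)$. As $[K:\Q]$ is prime to $p$, it maps to zero in $\rH^1(\Q,A)$, and $Z_\rho\simeq A$ over $\Q$.

The space $A(K)\otimes\Q$ is a nonzero representation of $\Dih_p$ without $\Z/p\Z$-invariants. So $\tau$ has a nonzero fixed vector in it, and $A(\Q)$ is infinite. By Assumption~\ref{assu:E}(2), the curve $E$ has no complex multiplication. The abelian subvarieties of $A$ over $K$ therefore correspond to the $\zeta$-stable $\Q$-subspaces of $\Q(\zeta)$, so $A$ is simple over $K$. It follows that $Z_\rho(\Q)$ is Zariski dense in $Z_\rho$.

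Each point of $Z_\rho(\Q)$ with distinct coordinates gives a hyperplane section of $C$ which is a closed point with residue field $F$, and these hyperplanes are dense in $|H|$. Proposition~\ref{prop:char} supplies infinitely many characters $\chi$, hence infinitely many fields $F$. This proves (3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Each of (1) and (2) implies (3), by Lemma~\ref{lem:nec}. Statement (4) implies (1). It also makes $Y(\Q)$ Zariski dense, so that every smooth projective model of $Y$ has a rational point, and (2) holds.

Assume (3). There are finitely many deficient primes, and none of them divides $2Np$, by (3) and Lemma~\ref{lem:Np}(1). By the Chinese remainder theorem and Dirichlet's theorem, there is a field $K$ satisfying Assumption~\ref{assu:K} in which the deficient primes $v\equiv1\pmod p$ split and the deficient primes $v\equiv-1\pmod p$ are inert. Theorem~\ref{thm:B} for this field gives (4).
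\end{proof}

\end{document}
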